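\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\def\er{{\mathbb R}}
\def\Ex{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\ve{\varepsilon}
\def\ind{\mathbf{1}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Operator norms of matrices with independent entries]{Operator norms of Gaussian matrices and of matrices with arbitrary independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Chevet's two-sided estimate to Gaussian matrices with an arbitrary variance profile, acting between arbitrary unconditional normed spaces. The constants are absolute; in particular, they do not depend on $p,q\in[1,\infty]$ for $\ell_p\to\ell_q$ norms. We use this to determine, up to constants depending only on $p$ and $q$, the expected $\ell_p\to\ell_q$ norm of any matrix with independent centered entries, provided that $1<p\le 2\le q<\infty$. For weighted random signs this proves the conjecture of Lata{\l}a and \'Swi\k{a}tkowski on the spectral norm, as well as its $\ell_p\to\ell_q$ version posed by Lata{\l}a and Strzelecka.
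\end{abstract}

\maketitle

\section{Introduction}

Fix a real matrix $A=(a_{ij})_{i\le m,j\le n}$ and put $G_A=(a_{ij}g_{ij})_{i\le m,j\le n}$. Throughout, the letter $g$ with various indices stands for independent standard Gaussian variables, and $\ve=(\ve_{ij})$ is a matrix of independent symmetric signs, independent of everything else. Given normed spaces $E=(\er^n,\|\cdot\|_E)$ and $F=(\er^m,\|\cdot\|_F)$, we look for the order of the mean of
\[
\|G_A\|_{E\to F}=\sup\Bigl\{\sum_{i,j}a_{ij}g_{ij}s_it_j\colon s\in B_{F^*},\ t\in B_E\Bigr\},
\]
where $B_E$ is the unit ball of $E$. We also ask the same question for non-Gaussian entries. If $E=\ell_p^n$ and $F=\ell_q^m$, we write $\|\cdot\|_{p\to q}$.

We use the following notation. The relation $f\lesssim h$ means that $f\le Ch$ with an absolute constant $C$, and $f\sim h$ means that $f\lesssim h\lesssim f$. Subscripts list the parameters on which the constants may depend. We let $[m]=\{1,\dots,m\}$ and $\Log x=\ln(x\vee e)$, and $p^*$ is the exponent conjugate to $p$. The rows and columns of a matrix $Y$ are $Y_{i\cdot}$ and $Y_{\cdot j}$, the entrywise product is denoted by $\circ$, and
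\[
D_1=\max_i\|A_{i\cdot}\|_{p^*},\qquad D_2=\max_j\|A_{\cdot j}\|_q.
\]

For $a_{ij}\equiv1$ the problem was solved by Chevet \cite{Ch}. For general $A$ the spectral norm was estimated by Lata{\l}a, van Handel and Youssef \cite{LvHY}, following \cite{BvH,vH}. Lata{\l}a and Strzelecka \cite[Theorem 2]{LSt} then proved the conjecture of \cite{GHLP}: for $p^*,q\in[2,\infty)$,
\begin{equation}\label{eq:LSt}
\Ex\|G_A\|_{p\to q}\sim_{p,q}D_1+D_2+\Ex\max_{i,j}|a_{ij}g_{ij}|.
\end{equation}
Their constant in the upper bound is at most of order $(p^*\vee q)^{13/2}$. They proposed the following two strengthenings of their theorem.

\begin{conj}\label{conj:sharp}
If $p\le2\le q$, then
\[
\Ex\|G_A\|_{p\to q}\lesssim\sqrt{p^*\wedge\Log n}\,D_1+\sqrt{q\wedge\Log m}\,D_2+\Ex\max_{i,j}|a_{ij}g_{ij}|.
\]
\end{conj}

\begin{conj}\label{conj:signs}
If $p\le2\le q$, then
\[
\Ex\|A\circ\ve\|_{p\to q}\sim_{p,q}D_1+D_2+\max_{k\ge0}\min_{|I|\le k}\sup_{\|s\|_{q^*},\|t\|_p\le1}\Bigl\|\sum_{i,j\notin I}a_{ij}\ve_{ij}s_it_j\Bigr\|_{L_{\Log k}}.
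\]
\end{conj}

Bednorz, Martynek and Meller \cite{BMM} recently put forward a candidate proof of Conjecture~\ref{conj:sharp}. Pellegrino and Teixeira \cite{PT} obtained the analogues of \eqref{eq:LSt} predicted in \cite{APSS} for the remaining pairs $(p,q)$, with constants depending on $p$ and $q$. The case $p=q=2$ of Conjecture~\ref{conj:signs} is the older conjecture of Lata{\l}a and \'Swi\k{a}tkowski \cite{LSw}. Lata{\l}a \cite{La} proved it up to a factor $\log\log\log(mn)$. Meller \cite{Me} treated the spectral norm for entries with regularly growing moments, up to a power of an iterated logarithm. To our knowledge, Conjecture~\ref{conj:signs} has remained open even for $p=q=2$.

Our first theorem covers all \emph{unconditional} norms, that is, norms invariant under changes of signs of coordinates. Put
\[
\sigma_i(t)=\Bigl(\sum_ja_{ij}^2t_j^2\Bigr)^{1/2},\qquad\tau_j(s)=\Bigl(\sum_ia_{ij}^2s_i^2\Bigr)^{1/2}.
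\]

\begin{thm}\label{thm:gauss}
For all unconditional spaces $E,F$ and every matrix $A$,
\[
\Ex\|G_A\|_{E\to F}\sim\Ex\sup_{t\in B_E}\bigl\|(g_i\sigma_i(t))_{i\le m}\bigr\|_F+\Ex\sup_{s\in B_{F^*}}\bigl\|(g_j\tau_j(s))_{j\le n}\bigr\|_{E^*}.
\]
\end{thm}

For $a_{ij}\equiv1$ this is Chevet's formula. For all $p,q\in[1,\infty]$ it gives, with absolute constants,
\[
\Ex\|G_A\|_{p\to q}\sim\Ex\bigl\|(g_i^2a_{ij}^2)_{i,j}\bigr\|_{p/2\to q/2}^{1/2}+\Ex\bigl\|(g_j^2a_{ij}^2)_{j,i}\bigr\|_{q^*/2\to p^*/2}^{1/2}.
\]

Our second theorem removes the Gaussian assumption from \eqref{eq:LSt}.

\begin{thm}\label{thm:general}
Let $p^*,q\in[2,\infty)$ and let $X=(X_{ij})_{i\le m,j\le n}$ have independent, integrable, centered entries. Define
\begin{gather*}
M=\Ex\max_i\|X_{i\cdot}\|_{p^*}+\Ex\max_j\|X_{\cdot j}\|_q,\qquad\widehat X_{ij}=\ve_{ij}(|X_{ij}|\wedge M),\\
\Lambda=\max_{k\ge0}\min_{|I|,|J|\le k}\sup_{\|s\|_{q^*},\|t\|_p\le1}\Bigl\|\sum_{i\notin I,\,j\notin J}\widehat X_{ij}s_it_j\Bigr\|_{L_{\Log k}}.
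\end{gather*}
Then
\[
M+\Lambda\lesssim\Ex\|X\|_{p\to q}\lesssim_{p,q}M+\Lambda.
\]
\end{thm}

A two-sided estimate for the spectral norm was known for identically distributed entries \cite{Se} and for Gaussian mixtures \cite{LvHY}. In both cases the term $M$ suffices. It does not suffice for weighted signs \cite{Se}.

\begin{rmk}
The upper constant in Theorem~\ref{thm:general} cannot be absolute. Take $X=\ve$, $p=2$, $q=n$ and let $m\to\infty$. About $2^{-n}m$ rows contain only ones, so $\Ex\|X\|_{2\to n}\gtrsim\sqrt n\,m^{1/n}$, whereas $M+\Lambda\lesssim\sqrt n+m^{1/n}+\sqrt{\Log m}$. We do not treat non-Gaussian entries outside the range $p\le2\le q$.
\end{rmk}

\subsection{Consequences of the main results}

An unconditional norm is \emph{$2$-convex} if $x\mapsto\|(|x_i|^{1/2})_i\|^2$ is convex, and \emph{normalized} if the standard unit vectors have norm one. For a vector $b$, let $(b_k^*)$ be the nonincreasing rearrangement of $(|b_k|)$ and put
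\[
|b|_{(q)}=\sqrt q\Bigl(\sum_{k>e^q}(b_k^*)^q\Bigr)^{1/q},\qquad|b|_{(\infty)}=0.
\]

\begin{cor}\label{cor:convex}
If $E^*$ and $F$ are unconditional, normalized and $2$-convex, then
\[
\Ex\|G_A\|_{E\to F}\sim\Ex\max_i\|(a_{ij}g_{ij})_j\|_{E^*}+\Ex\max_j\|(a_{ij}g_{ij})_i\|_F.
\]
In particular, for all $p^*,q\in[2,\infty]$,
\begin{equation}\label{eq:explicit}
\Ex\|G_A\|_{p\to q}\sim\max_i|A_{i\cdot}|_{(p^*)}+\max_j|A_{\cdot j}|_{(q)}+\Ex\max_{i,j}|a_{ij}g_{ij}|.
\end{equation}
\end{cor}

Since $|A_{\cdot j}|_{(q)}=0$ for $q\ge\ln m$, estimate \eqref{eq:explicit} contains Conjecture~\ref{conj:sharp}. We claim no priority over \cite{BMM} for this particular consequence. Our argument is different and does not use that paper.

\begin{cor}\label{cor:signs}
Conjecture~\ref{conj:signs} is true. In particular, so is the conjecture of Lata{\l}a and \'Swi\k{a}tkowski.
\end{cor}

\subsection{Strategy of the proofs}

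Let $V=[m]\sqcup[n]$ and $N=m+n$. We regard rows and columns as vertices of a bipartite graph, and entries as its edges. Thus $Y_{uv}=Y_{vu}=Y_{ij}$ if $\{u,v\}$ consists of row $i$ and column $j$, and $Y_{uv}=0$ otherwise. For $U\subset V$, the matrix $Y_U$ is obtained by keeping only the entries whose row and column both lie in $U$. Matrices carry the Hilbert--Schmidt norm $\|\cdot\|_2$ and the corresponding scalar product.

For $x=(s,t)\in\er^V$ let $A_x=(a_{ij}s_it_j)$. Let $\lambda(x)\in\er^V$ list the Euclidean lengths of the rows and columns of $A_x$, so that $\lambda_i(x)=|s_i|\sigma_i(t)$ and $\lambda_j(x)=|t_j|\tau_j(s)$. Both theorems rest on the following estimate, in which $G=(g_{ij})$.

\begin{prop}\label{prop:sets}
For every bounded nonempty set $W\subset\er^V$,
\[
\Ex\sup_{x\in W}\langle G,A_x\rangle\lesssim\Ex\sup_{x\in W}\sum_{v\in V}|g_v|\lambda_v(x).
\]
\end{prop}

Van Handel \cite{vH} introduced such a comparison by means of Slepian's lemma. His approach produces an additional term, caused by the negative spectrum of the variance profile; see also \cite[Section 5]{LSt}. Related row and column lengths are chained in \cite{BMM}. We observe $A_x$ through a matrix of Poisson variables with means proportional to $a_{ij}^2s_i^2t_j^2$. Its row and column sums form a sufficient statistic for $x$, a classical fact about contingency tables (see \cite{DS}). Their distributions are governed by the lengths of the rows and columns, so the entropy of the observation can be estimated in terms of $\lambda(W)$.

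In everything that concerns Theorem~\ref{thm:general} we fix $p^*,q\in[2,\infty)$ and write $\rho=p^*\vee q$ and $\|\cdot\|=\|\cdot\|_{p\to q}$. We put $q_v=p^*$ for rows and $q_v=q$ for columns. For a matrix $Y$ and a random matrix $X$ let
\begin{gather*}
L(Y)=\max_{v\in V}\|(Y_{uv})_u\|_{q_v},\qquad
R_r(X)=\sup_{\|s\|_{q^*},\|t\|_p\le1}\Bigl\|\sum_{i,j}X_{ij}s_it_j\Bigr\|_{L_r},\\
\Phi_r(Y)=\max\bigl\{\|Y\circ b\|\colon b\in[-1,1]^{m\times n},\ \|b\|_2^2\le r\bigr\}.
\end{gather*}
By Hitczenko's estimate \cite{Hi}, for $r\ge2$ and real numbers $c_e$,
\begin{equation}\label{eq:Hit}
\Bigl\|\sum_e\ve_ec_e\Bigr\|_{L_r}\sim\max\Bigl\{\sum_eb_ec_e\colon|b_e|\le1,\ \sum_eb_e^2\le r\Bigr\}.
\end{equation}
Hence $R_r(Y\circ\ve)\sim\Phi_r(Y)$. Theorem~\ref{thm:general} follows from two dimension dependent bounds. The first handles the signs of the entries and the second their moduli.

\begin{prop}\label{prop:signs}
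If $r\ge2\vee\ln N$, then $(\Ex\|A\circ\ve\|^r)^{1/r}\lesssim_\rho L(A)+\Phi_r(A)$.
\end{prop}

\begin{prop}\label{prop:moduli}
Let $X$ have independent, symmetric, bounded entries such that $\sum_u\Ex|X_{uv}|^{q_v}\le1$ for all $v\in V$. If $r\ge2\vee\ln N$, then
\[
\Phi_r(X)\le10+4L(X)+\Psi
\]
for a nonnegative random variable $\Psi$ with $\|\Psi\|_{L_r}\lesssim_\rho R_r(X)$.
\end{prop}

To prove Proposition~\ref{prop:signs} we show that the rows and columns on which the Gaussian weights $(g_v)$ are atypical form only small clusters. Proposition~\ref{prop:sets} then reduces the problem to submatrices of polylogarithmic size, and two such reductions suffice. Counting connected sets and splitting off small entries are ideas already used for signs in \cite{BL,La}. Proposition~\ref{prop:moduli} comes from a weighted union bound over spanning trees.

\subsection{Organization of the paper}

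Section~\ref{sect:main} derives the theorems and corollaries from the three propositions. These are proved in Sections~\ref{sect:poisson}, \ref{sect:signs} and \ref{sect:moduli}, respectively. The last two sections use Proposition~\ref{prop:sets} and Corollary~\ref{cor:convex}, but not Theorem~\ref{thm:general}. Symmetrization, the contraction principle, Gaussian concentration, and the inequalities of L\'evy and Sudakov--Fernique are used in their standard forms \cite{LT}.

\section{Proofs of the theorems and their corollaries}\label{sect:main}

\subsection{Gaussian entries}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Let $W=B_{F^*}\times B_E$. By unconditionality, the two terms in the theorem equal $\Ex\sup_W\sum_i|g_i|\lambda_i(x)$ and $\Ex\sup_W\sum_j|g_j|\lambda_j(x)$. So the upper bound is Proposition~\ref{prop:sets}.

For the lower bound, center the variables $|g_i|$ and symmetrize to get
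\[
\Ex\sup_W\sum_i|g_i|\lambda_i(x)\le\sqrt{2/\pi}\,\sup_W\sum_i\lambda_i(x)+2\Ex\sup_W\sum_ig_i\lambda_i(x).
\]
The first summand is $\sup_W\Ex\sum_i|\sum_ja_{ij}g_{ij}s_it_j|\le\Ex\|G_A\|_{E\to F}$. Since
\[
\sum_i(\lambda_i(x)-\lambda_i(x'))^2\le\|A_x-A_{x'}\|_2^2,
\]
the Sudakov--Fernique inequality bounds the second summand by $2\Ex\|G_A\|_{E\to F}$. Columns are treated in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
The lower bound in the first assertion is clear. The assumptions give $\|\cdot\|_{E^*}\le\|\cdot\|_2$, so $B_E\subset B_2^n$. By $2$-convexity of $F$, for $t\in B_E$,
\[
\|(g_i\sigma_i(t))_i\|_F^2\le\sum_jt_j^2\|(a_{ij}g_i)_i\|_F^2\le\max_j\|(a_{ij}g_i)_i\|_F^2.
\]
The lower bound of Theorem~\ref{thm:gauss} for the pair $\ell_1^n,F$ shows that
\[
\Ex\max_j\|(a_{ij}g_i)_i\|_F\lesssim\Ex\|G_A\|_{\ell_1\to F}=\Ex\max_j\|(a_{ij}g_{ij})_i\|_F.
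\]
Transposition and Theorem~\ref{thm:gauss} give the first assertion.

For \eqref{eq:explicit} it remains to check that, for $2\le q<\infty$,
\[
\Ex\max_j\|(a_{ij}g_{ij})_i\|_q\sim\max_j|A_{\cdot j}|_{(q)}+\Ex\max_{i,j}|a_{ij}g_{ij}|.
\]
Let $K=\lfloor e^q\rfloor$. The $K$ largest coefficients of each column contribute at most $e\max_{i,j}|a_{ij}g_{ij}|$ to its norm. To the other coefficients we apply the bound
\[
\Ex\max_j\|(a_{ij}g_{ij})_i\|_q\lesssim\sqrt q\,D_2+\Ex\max_{i,j}|a_{ij}g_{ij}|
\]
from \cite[Remark 1.4]{GHLP}. Conversely, split a rearranged column $b$ into consecutive groups of $K$ coordinates. Keeping the largest Gaussian variable in each group and using Jensen's inequality, we get
\[
\Ex\|(b_ig_i)_i\|_q\gtrsim\sqrt{\ln K}\Bigl(\sum_{l\ge1}(b_{lK}^*)^q\Bigr)^{1/q}\gtrsim K^{-1/q}|b|_{(q)}\gtrsim|b|_{(q)}.\qedhere
\]
\end{proof}

\subsection{General entries}

We first record some simple facts. Since $p\le q$, the norm of a block diagonal matrix is the largest norm of a block. Minkowski's inequality in $\ell_{q/2}$ gives
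\begin{equation}\label{eq:mink}
\Bigl\|\Bigl(\Bigl(\sum_jY_{ij}^2t_j^2\Bigr)^{1/2}\Bigr)_i\Bigr\|_q\le\max_j\|Y_{\cdot j}\|_q\qquad\text{for }\|t\|_p\le1.
\end{equation}
By the Cauchy--Schwarz inequality and duality it follows that
\begin{equation}\label{eq:mult}
\|Y\circ b\|\le\min\Bigl\{\max_i\|b_{i\cdot}\|_2\max_j\|Y_{\cdot j}\|_q,\ \max_j\|b_{\cdot j}\|_2\max_i\|Y_{i\cdot}\|_{p^*}\Bigr\}.
\end{equation}
In particular, if every vertex selects at most one incident entry of $Y$, then the matrix of selected entries has norm at most $2L(Y)$. Finally, \eqref{eq:explicit} and the contraction principle yield
\begin{equation}\label{eq:crude}
\Ex\|Y\circ\ve\|\lesssim_\rho L(Y)+\Ex\max_{i,j}|Y_{ij}g_{ij}|.
\end{equation}

The next lemma is a version of the Kahane--Hoffmann-J{\o}rgensen inequality.

\begin{lem}\label{lem:HJ}
Let $S$ be a finite sum of independent symmetric variables bounded by one. If $u\ge0$, $r>0$ and $\Pr(|S|>u)\le e^{-r}/2$, then $\|S\|_{L_{r'}}\le(u+1)(1+r'/r)$ for all $r'\ge1$.
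\end{lem}

\begin{proof}
Let $S^*$ be the largest modulus of a partial sum. Stopping at the first passage over $z\ge0$ and applying L\'evy's inequality to the remaining summands, we get $\Pr(S^*>z+u+1)\le e^{-r}\Pr(S^*>z)$. Hence $|S|/(u+1)$ is stochastically dominated by $1+\mathcal E/r$, where $\mathcal E$ is a standard exponential variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By homogeneity we may assume that $M=1/3$. For $u\ge2M$ we have $\Pr(\max_{i,j}|X_{ij}|>u)\le1/2$, so by independence
\[
\sum_{i,j}\Pr(|X_{ij}|>u)\le2\Pr\bigl(\max_{i,j}|X_{ij}|>u\bigr).
\]
Integration gives $\Ex\sum_{i,j}(|X_{ij}|-2M)_+\le2M$. Since $M\le2\Ex\|X\|$, symmetrization and contraction show that
\[
\Ex\|X\|\sim1+\Ex\|\widehat X\|.
\]
Fix $v$ and let $S=\sum_u|\widehat X_{uv}/M|^{q_v}$. Then $\Pr(S\le2^{q_v})\ge1/2$ and $\operatorname{Var}S\le\Ex S$. Chebyshev's inequality forces $\Ex S\le2^{q_v+1}\le3^{q_v}$. Thus
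\begin{equation}\label{eq:normal}
|\widehat X_{uv}|\le1,\qquad\Ex L(\widehat X)\le1,\qquad\sum_u\Ex|\widehat X_{uv}|^{q_v}\le1\quad\text{for all }v.
\end{equation}
Let $\Lambda_k$ be the $k$-th term of the maximum defining $\Lambda$.

\emph{Lower bound.} We follow the scheme of \cite{LSw}. Let $\eta=\Ex\|\widehat X\|$; we need to show that $\Lambda_k\lesssim1+\eta$. Suppose that $\|s\|_{q^*},\|t\|_p\le1$ and $\|s\|_\infty\le\delta$. By \eqref{eq:normal} and H\"older's inequality,
\[
\sum_{i,j}s_i^2t_j^2\,\Ex\widehat X_{ij}^2\le\delta\max_j\sum_i|s_i|\,\|\widehat X_{ij}\|_{L_2}\le\delta,
\]
so Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\Bigl\|\sum_{i,j}\widehat X_{ij}s_it_j\Bigr\|_{L_r}\lesssim\sqrt{r\delta}+r\delta\qquad\text{for }r\ge1.
\end{equation}
The same holds if $\|t\|_\infty\le\delta$ instead. Taking $\delta=1$ settles the case $k<16$.

Let $k\ge16$ and $\delta=k^{-1/4}$. By \eqref{eq:bern}, deleting the coordinates of $s$ and $t$ of modulus at most $\delta$ changes the $L_{\ln k}$-norm of the sum by at most an absolute constant $C$. The remaining vectors have supports of size at most $\sqrt k$. We can therefore choose successively $\lfloor\sqrt k\rfloor+1$ pairs $(s,t)$ with disjoint supports, whose sums $S_l=\sum_{i,j}\widehat X_{ij}s_it_j$ satisfy $\|S_l\|_{L_{\ln k}}\ge\Lambda_k-C$. These sums are independent and $\max_l|S_l|\le\|\widehat X\|$, so $\prod_l\Pr(|S_l|\le2\eta)\ge1/2$. Hence for some $l$,
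\[
\Pr(|S_l|>2\eta)\le k^{-1/2}\le k^{-1/4}/2.
\]
Lemma~\ref{lem:HJ} gives $\Lambda_k\le C+5(2\eta+1)$.

\emph{Upper bound.} We adapt the block decomposition of \cite{LvHY,LSw,LSt}. Let $n_k=2^{5^k}$ for $k\ge0$, and let $I_k,J_k$ attain the minimum in $\Lambda_{n_k}$. We take $I_k=[m]$ and $J_k=[n]$ once $n_k\ge m\vee n$. Put $\mu_{uv}=\Ex|\widehat X_{uv}|^\rho$, so that $\sum_u\mu_{uv}\le1$. Define $V_0=\emptyset$ and
\[
V_{k+1}=V_k\cup I_k\cup J_k\cup\{u\colon\mu_{uv}>n_k^{-3}\text{ for some }v\in V_k\}.
\]
Then $|V_k|\le n_k$ by induction, since $3n_k+n_k^4\le n_{k+1}$. The sets $U_k=V_k\setminus V_{k-1}$, $k\ge1$, partition $V$. Write $\widehat X=X'+X''$, where $X'$ consists of the entries joining $U_k$ and $U_l$ with $|k-l|\le1$.

The matrix $X'$ is a sum of three block diagonal matrices, so $\|X'\|\le3\max_{k\ge1}\|X_k\|$, where $X_k=\widehat X_{U_k\cup U_{k+1}}$. Let $r_k=5^{k+1}\ge\ln n_{k+1}$. For $k\ge2$ the matrix $X_k$ avoids $I_{k-2}\cup J_{k-2}$, hence $R_{\Log n_{k-2}}(X_k)\le\Lambda$. Lemma~\ref{lem:HJ} with $u=2e\Lambda$ and $r=\Log n_{k-2}$ gives
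\[
R_{r_k}(X_k)\lesssim1+\Lambda.
\]
This also holds for $k=1$, by \eqref{eq:bern}. For any nonnegative variables $Z_k$,
\begin{equation}\label{eq:max}
\Ex\max_{k\ge1}Z_k\le3\max_{k\ge1}\|Z_k\|_{L_{r_k}},
\end{equation}
because $z\le2+2^{1-r_k}z^{r_k}$ for $z\ge0$. We apply \eqref{eq:max} and Proposition~\ref{prop:signs} conditionally on the moduli of the entries. Then we apply Proposition~\ref{prop:moduli} and \eqref{eq:max} once more. This yields
\[
\Ex\max_k\|X_k\|\lesssim_\rho\Ex L(\widehat X)+\Ex\max_k\Phi_{r_k}(X_k)\lesssim_\rho1+\max_kR_{r_k}(X_k)\lesssim1+\Lambda.
\]

Each entry of $X''$ joins some $u\in U_k$, $k\ge3$, with some $v\in V_{k-2}$. For every such $u$, remove one entry of largest modulus among those joining it to $V_{k-2}$; the choice depends only on the moduli. The removed entries form a matrix of norm at most $2L(\widehat X)$. Let $Y$ be what remains. An entry $Y_{uv}$ is dominated in modulus by another entry $\widehat X_{uv'}$ with $v'\in V_{k-2}$, and $\mu_{uv'}\le n_{k-2}^{-3}$ because $u\notin V_{k-1}$. By independence,
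\[
\Ex\sum_{i,j}|Y_{ij}|^{2\rho}\le\sum_{k\ge3}\ \sum_{\substack{v,v'\in V_{k-2}\\v\ne v'}}\ \sum_{u\in U_k}\mu_{uv}\mu_{uv'}\le\sum_{k\ge3}n_{k-2}^{-1}\le1.
\]
Thus $\Ex\max_{i,j}|Y_{ij}g_{ij}|\lesssim_\rho1$. A conditional application of \eqref{eq:crude} gives $\Ex\|Y\|\lesssim_\rho1$, and so $\Ex\|X''\|\lesssim_\rho1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signs}]
If $p=1$ or $q=\infty$, the norm is deterministic and equals $D_1\vee D_2$, so the assertion is trivial. Otherwise apply Theorem~\ref{thm:general} to $X=A\circ\ve$. Here $M=D_1+D_2$ and $\widehat X$ is distributed as $X$. The third term in Conjecture~\ref{conj:signs} is at least $\Lambda$. It is also at most $C\Lambda$: replace $I,J$ by $I\cup J$, and use $\Log(2k+1)\le2\Log k$ together with the bound $\|S\|_{L_{2r}}\lesssim\|S\|_{L_r}$ for Rademacher sums.
\end{proof}

\section{Poisson sampling}\label{sect:poisson}

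In this section we prove Proposition~\ref{prop:sets}. The Shannon entropy $H(Q)$ of a discrete random variable is subadditive, and $H(Q)\le\Ex\ln(1/\pi(Q))$ for every subprobability $\pi$. The next lemma is standard. Bounds like (i) underlie information-theoretic chaining \cite{AAV}, and bounds like (ii) are used in Bayesian estimation \cite{HO}.

\begin{lem}\label{lem:entropy}
Let $Q$ be a discrete random variable.

(i) If $G$ is a standard Gaussian vector defined on the same probability space, then $\Ex\|\Ex(G\mid Q)\|_2^2\le2H(Q)$.

(ii) Let $w$ take finitely many values, and let $P_x$ be the law of $Q$ given $w=x$. Suppose that a map $f$ with values in a Euclidean space satisfies
\[
\sum_z\sqrt{P_x(z)P_{x'}(z)}\le\exp\bigl(-\|f(x)-f(x')\|_2^2\bigr)\qquad\text{for all }x,x'.
\]
Then $2\Ex\|f(w)-\Ex(f(w)\mid Q)\|_2^2\le H(Q)$.
\end{lem}

\begin{proof}
Let $P$ be the law of $Q$ and let $y=\Ex(G\mid Q=z)$. By Jensen's inequality,
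\[
e^{\|y\|_2^2}\le\Ex\bigl(e^{\langle y,G\rangle}\mid Q=z\bigr)\le e^{\|y\|_2^2/2}/P(z).
\]
Taking logarithms and averaging proves (i).

For (ii), let $\nu$ be the law of $w$, and let $w'$ be a conditionally independent copy of $w$ given $Q$. Then
\[
\Ex\bigl[P(Q)e^{\|f(w)-f(w')\|_2^2}\bigr]=\sum_{x,x'}\nu(x)\nu(x')e^{\|f(x)-f(x')\|_2^2}\sum_zP_x(z)P_{x'}(z)\le1.
\]
Jensen's inequality gives $\Ex\|f(w)-f(w')\|_2^2\le H(Q)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sets}]
By approximation and scaling we may assume that $W$ is finite and $\Ex\max_W\sum_v|g_v|\lambda_v(x)=1$. Then for $x\in W$,
\begin{equation}\label{eq:l1}
\|A_x\|_2\le\|\lambda(x)\|_2\le\|\lambda(x)\|_1\le\sqrt{\pi/2}.
\end{equation}
Let $w=w(G)\in W$ maximize $\langle G,A_x\rangle$. We have to show that $\Ex\langle G,A_w\rangle\lesssim1$.

\emph{Step 1. Selection of rows and columns.} We have $\Ex\max_W\sum_vg_v\lambda_v(x)\le1$. By Talagrand's majorizing measure theorem \cite{Ta} and \eqref{eq:l1}, there are sets $T_l\subset\er^V$, $l\ge0$, with $T_0=\{0\}$ and $|T_l|\le2^{2^l}$, such that
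\[
\sum_{l\ge0}2^{l/2}d_l(x)\lesssim1\quad\text{for all }x\in W,\qquad\text{where }d_l(x)=\min_{y\in T_l}\|\lambda(x)-y\|_2.
\]
For $k\ge0$ let $l(k,x)$ be the least $l$ with $2^kd_l(x)\le2^{l/2}$, and put
\[
h_k(x)=2^{l(k,x)}+\sum_v\ln\bigl(1+4^k\lambda_v(x)^2\bigr).
\]
If $l(k,x)=l\ge1$, then $2^{-k}<2^{-(l-1)/2}d_{l-1}(x)$. So the sum of $2^{l-k}$ over all such $k$ is at most $4\cdot2^{(l-1)/2}d_{l-1}(x)$. Moreover, $\sum_k2^{-k}\ln(1+4^kc^2)\lesssim c$ for $c\ge0$. Together with \eqref{eq:l1} this gives
\begin{equation}\label{eq:budget}
\sum_{k\ge0}2^{-k}h_k(x)\lesssim1.
\end{equation}

Choose a point $y\in T_{l(k,x)}$ nearest to $\lambda=\lambda(x)$ and let $S_k(x)=\{v\colon|y_v|>2^{-k}\}$. If $v\in S_k(x)$, then $\lambda_v\ge2^{-k-1}$ or $|\lambda_v-y_v|\ge2^{-k-1}$. If $v\notin S_k(x)$, then $\lambda_v\le2^{1-k}$ or $\lambda_v\le2|\lambda_v-y_v|$. Consequently,
\begin{equation}\label{eq:Sk}
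|S_k(x)|+4^k\sum_{v\notin S_k(x)}\lambda_v^2\le4\sum_v\min\{1,4^k\lambda_v^2\}+4^{k+1}\|\lambda-y\|_2^2\lesssim h_k(x).
\end{equation}
In particular, the matrix $A_x^k=(A_x)_{S_k(x)}$ satisfies
\begin{equation}\label{eq:trunc}
4^k\|A_x-A_x^k\|_2^2\lesssim h_k(x).
\end{equation}
The set $S_k(x)$ is determined by the pair $(l,y)$. Giving this pair the mass $2^{-l-1}2^{-2^l}$, we see that $H(S_k(w))\lesssim\Ex h_k(w)$.

\emph{Step 2. The observation.} Fix $k$. Given $G$, with $w=x$, draw independent Poisson variables $\Pi_{ij}$ with means $4^k(A_x^k)_{ij}^2$. For $v\in S_k(x)$ let $z_v=\sgn(x_v)\sum_u\Pi_{uv}$, and put
\[
Q_k=\bigl(S_k(x),(z_v)_{v\in S_k(x)}\bigr).
\]
The conditional mean of $|z_v|$ is at most $4^k\lambda_v(x)^2$. We use the subprobability $z\mapsto\frac13(1+|z|)^{-2}$ on the integers, Jensen's inequality and \eqref{eq:Sk} to get
\begin{equation}\label{eq:HQ}
H(Q_k)\le H(S_k(w))+\Ex\sum_{v\in S_k(w)}\bigl(\ln3+2\ln(1+|z_v|)\bigr)\lesssim\Ex h_k(w).
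\end{equation}

Consider the signed matrix $\widetilde\Pi=(\sgn(a_{ij}s_it_j)\Pi_{ij})$. We claim that its law given $w=x$ and $Q_k$ does not depend on $x$. Indeed, if $S=S_k(x)$ and $\nu$ is a matrix of nonnegative integers supported on the rows and columns in $S$, then
\[
\Pr(\Pi=\nu\mid w=x)=e^{-4^k\|A_x^k\|_2^2}\prod_{v\in S}|x_v|^{2\sum_u\nu_{uv}}\prod_{i,j\in S}\frac{(4^ka_{ij}^2)^{\nu_{ij}}}{\nu_{ij}!}.
\]
The first two factors are constant once the row and column sums $|z_v|$ are fixed, and the last one involves $x$ only through $S$. Moreover, $\widetilde\Pi_{ij}=\sgn(a_{ij}z_iz_j)\Pi_{ij}$ for $i,j\in S$. This proves the claim.

Let $P_x$ and $\widetilde P_x$ be the laws of $Q_k$ and $\widetilde\Pi$ given $w=x$. By the claim, $\widetilde P_x$ is the image of $P_x$ under a Markov kernel that does not depend on $x$. By the Cauchy--Schwarz inequality, such a kernel can only increase the affinity $\sum_z\sqrt{P_x(z)P_{x'}(z)}$. The affinity of the laws of $\sgn(c)\operatorname{Poiss}(c^2)$ and $\sgn(c')\operatorname{Poiss}(c'^2)$ equals $e^{-(c-c')^2/2}$ if $cc'\ge0$, and $e^{-(c^2+c'^2)/2}$ otherwise. In both cases it is at most $e^{-(c-c')^2/4}$. Affinity is multiplicative over independent coordinates, so
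\[
\sum_z\sqrt{P_x(z)P_{x'}(z)}\le\exp\bigl(-4^{k-1}\|A_x^k-A_{x'}^k\|_2^2\bigr).
\]
Lemma~\ref{lem:entropy}(ii) with $f(x)=2^{k-1}A_x^k$, together with \eqref{eq:trunc} and \eqref{eq:HQ}, yields
\begin{equation}\label{eq:mmse}
4^k\,\Ex\|A_w-\Ex(A_w^k\mid Q_k)\|_2^2\lesssim\Ex h_k(w).
\end{equation}

\emph{Step 3. Chaining.} Draw the observations $Q_k$, $k\ge0$, independently given $G$. Let $\mathcal F_k=\sigma(Q_0,\dots,Q_k)$, let $\mathcal F_{-1}$ be trivial, and put
\[
Z_k=\Ex(A_w\mid\mathcal F_k),\qquad e_k^2=\Ex\|A_w-Z_k\|_2^2.
\]
Conditional expectation is the best approximation in $L_2$. So \eqref{eq:l1}, \eqref{eq:budget} and \eqref{eq:mmse} give $\sum_{k\ge-1}2^ke_k^2\lesssim1$; in particular, $Z_k\to A_w$ in $L_2$. Since $\Ex G=0$ and $\Ex\|Z_k-Z_{k-1}\|_2^2\le e_{k-1}^2$, Lemma~\ref{lem:entropy}(i) implies
\begin{align*}
\Ex\langle G,A_w\rangle&=\sum_{k\ge0}\Ex\bigl\langle\Ex(G\mid\mathcal F_k),Z_k-Z_{k-1}\bigr\rangle\le\sum_{k\ge0}\Bigl(2\sum_{l\le k}H(Q_l)\Bigr)^{1/2}e_{k-1}\\
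&\le\sum_{k\ge0}\Bigl(2^{-k}\sum_{l\le k}H(Q_l)+2^{k-1}e_{k-1}^2\Bigr)\lesssim1+\sum_{l\ge0}2^{-l}H(Q_l).
\end{align*}
The last sum is bounded by \eqref{eq:HQ} and \eqref{eq:budget}.
\end{proof}

\section{Dimension dependent bounds for random signs}\label{sect:signs}

The aim of this section is to prove Proposition~\ref{prop:signs}. We may assume that $a_{ij}\ge0$ and $L(A)\le1$.

\subsection{Atypical stars form small clusters}

In this subsection $r\ge2\vee\ln N$, $A\ne0$, and all nonzero entries of $A$ exceed $1/r$. An \emph{edge} is a nonzero entry. Its \emph{level} $\ell_{uv}$ is the integer $\ell\ge1$ with $2^{-\ell}<a_{uv}\le2^{1-\ell}$. The largest level $\ell_0$ satisfies $2^{\ell_0}<2r$. For $\theta\colon V\to\{0,\dots,\ell_0\}$, let $\mathcal P_\theta$ be the partition of $V$ into the components of the graph formed by the edges with $\ell_{uv}\le\theta(u)\vee\theta(v)$.

\begin{lem}\label{lem:perc}
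There are constants $K,\kappa\ge1$ depending only on $\rho$, and a closed convex set $\mathcal G\subset[0,\infty)^V$ with $\Pr((|g_v|)_v\notin\mathcal G)\le1/N$, with the following property. For each $\xi\in\mathcal G$ there is $\theta$ such that all blocks of $\mathcal P_\theta$ have at most $r^\kappa$ elements and
\begin{equation}\label{eq:good}
\bigl\|\bigl(a_{uv}\xi_u\ind_{\{\ell_{uv}>\theta(v)\}}\bigr)_u\bigr\|_{q_v}\le K\qquad\text{for all }v\in V.
\end{equation}
\end{lem}

\begin{proof}
The count below is in the spirit of the tree graph inequalities of \cite{AN}. Let $\Gamma_\ell$ be the graph of edges of level at most $\ell$. Its degrees do not exceed $2^{\rho\ell}$, so its balls of radius $6$ have at most $\beta^\ell$ elements, where $\beta=2^{6(\rho+1)}$. Put $\Delta=\beta^{\ell_0}\le(2r)^{6(\rho+1)}$ and $k=\lceil r\rceil$.

A \emph{star} is a pair $\alpha=(v,\ell)$ whose set of leaves $\partial\alpha=\{u\colon\ell_{uv}=\ell\}$ is nonempty; we write $\ell_\alpha=\ell$. Let $\widehat\alpha$ be the ball of radius $3$ around $v$ in $\Gamma_\ell$. Two stars $\alpha,\alpha'$ are \emph{adjacent} if $\widehat\alpha\cap\widehat\alpha'\ne\emptyset$. A star of level $\ell$ is adjacent to at most $\beta^{\ell+\ell'}$ stars of level $\ell'$. Define the convex function
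\[
f_\alpha(\xi)=\|(\xi_u)_{u\in\partial\alpha}\|_{q_v}-\sqrt\rho\,|\partial\alpha|^{1/q_v}.
\]
It is $1$-Lipschitz and $\Ex f_\alpha(g)\le0$, so $\Ex e^{cf_\alpha(g)}\le e^{c^2/2}$ for $c\ge0$. Choose $K_0=K_0(\rho)$ with $4\sum_{\ell\ge1}\beta^{2\ell}e^{-K_0^2\ell/2}\le e^{-2}$.

A \emph{pattern} is an ordered rooted tree with at most $k$ childless nodes, whose nodes are labelled by stars. We require that the labels have pairwise disjoint sets of leaves and that neighbouring nodes carry adjacent stars. Writing $h$ for the number of nodes, put
\[
\Xi(\xi)=\sum_{\text{patterns}}h^k\exp\Bigl(\sum_{\text{labels }\alpha}K_0\sqrt{\ell_\alpha}\bigl(f_\alpha(\xi)-K_0\sqrt{\ell_\alpha}\bigr)\Bigr).
\]
This function is convex. There are at most $4^h$ ordered rooted trees with $h$ nodes. Fix one with at most $k$ childless nodes, and fix the levels $\ell_a$ of its nodes $a$. If $c_a$ is the number of children of $a$, then $\sum_a(c_a-1)_+\le k$. Hence the number of labellings is at most
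\[
N\prod_a\beta^{\ell_a(1+c_a)}\le N\Delta^k\prod_a\beta^{2\ell_a}.
\]
Within a pattern the variables $f_\alpha(g)$ are independent. Therefore
\[
\Ex\,\Xi(g)\le N\Delta^k\sum_{h\ge1}h^ke^{-2h}\le N\Delta^kk!\le N(k\Delta)^k.
\]
Let $\mathcal G=\{\xi\in[0,\infty)^V\colon\Xi(\xi)\le(e^2k\Delta)^k\}$. By Markov's inequality, the exceptional probability is at most $Ne^{-2k}\le1/N$.

Fix $\xi\in\mathcal G$ and call $\alpha$ \emph{bad} if $f_\alpha(\xi)>K_0\sqrt{\ell_\alpha}$. Let $\theta(v)$ be the largest level of a bad star centered at $v$, or $0$ if there is none. Since $\sum_\ell2^{-\ell q_v}|\partial(v,\ell)|\le1$, the left side of \eqref{eq:good} is at most
\[
2\sqrt\rho+K_0\sum_{\ell\ge1}2^{1-\ell}\sqrt\ell=:K.
\]

It remains to bound the blocks. Go through the bad stars in order of nonincreasing level, keeping a star if it shares no leaf with those kept before. Every bad star $(v,\ell)$ shares a leaf with a kept star $\alpha$ of level at least $\ell$. Then $v$ and all its neighbours in $\Gamma_\ell$ belong to $\widehat\alpha$. Hence every block of $\mathcal P_\theta$ other than a singleton is contained in $\bigcup_{\alpha\in\mathcal C}\widehat\alpha$, where $\mathcal C$ is a connected component of the kept stars under adjacency.

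Fix an ordered rooted spanning tree of $\mathcal C$. For a $k$-tuple of elements of $\mathcal C$, the union of their paths to the root is a pattern with only bad labels. A pattern with $h$ nodes arises from at most $h^k$ tuples. Thus $|\mathcal C|^k\le\Xi(\xi)$, and the block has at most $\Delta|\mathcal C|\le e^2k\Delta^2\le r^\kappa$ elements for a suitable $\kappa=\kappa(\rho)$.
\end{proof}

\subsection{Reduction to small submatrices}

\begin{lem}\label{lem:local}
Let $L(A)\le1$ and $r\ge2\vee\ln N$, and let $A'=(a_{ij}\ind_{\{a_{ij}>1/r\}})$. Then
\[
\Ex\|A\circ\ve\|\lesssim_\rho1+\Ex\max_{|U|\le r^\kappa}\|(A'\circ\ve)_U\|.
\]
\end{lem}

\begin{proof}
By \eqref{eq:crude}, $\Ex\|(A-A')\circ\ve\|\lesssim_\rho1$. So we may assume that $A=A'\ne0$. Take $\mathcal G$ from Lemma~\ref{lem:perc} and let
\[
W=\bigl\{x\in B_{q^*}^m\times B_p^n\colon\langle\xi,\lambda(x)\rangle\le4K\text{ for all }\xi\in\mathcal G\bigr\}.
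\]
On $W$ we have $\|\lambda(x)\|_2\le\sqrt2$. The contraction principle, Proposition~\ref{prop:sets} and the Cauchy--Schwarz inequality give
\[
\Ex\sup_{x\in W}\langle\ve,A_x\rangle\lesssim4K+\sqrt2\,\Ex\bigl(\|(g_v)_v\|_2\ind_{\{(|g_v|)_v\notin\mathcal G\}}\bigr)\le4K+\sqrt2.
\]
It therefore suffices to show that, for every fixed matrix of signs $\ve$,
\begin{equation}\label{eq:det}
\|A\circ\ve\|\le64\sup_{x\in W}\langle\ve,A_x\rangle+12\max_{|U|\le r^\kappa}\|(A\circ\ve)_U\|.
\end{equation}

Fix $x=(s,t)\in B_{q^*}^m\times B_p^n$ and put
\[
\lambda_u^\theta=|x_u|\Bigl(\sum_va_{uv}^2x_v^2\ind_{\{\ell_{uv}>\theta(v)\}}\Bigr)^{1/2}.
\]
Call $\theta$ admissible if the blocks of $\mathcal P_\theta$ have at most $r^\kappa$ elements. By H\"older's inequality, \eqref{eq:mink} and its transpose, condition \eqref{eq:good} implies $\langle\xi,\lambda^\theta\rangle\le2K$. Thus every $\xi\in\mathcal G$ satisfies this inequality for some admissible $\theta$. The set $\mathcal G$ is convex and there are finitely many $\theta$. By the minimax theorem there is a random admissible $\theta$ such that $\langle\xi,\Ex\lambda^\theta\rangle\le2K$ for all $\xi\in\mathcal G$.

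Let $\bar\theta(v)$ be an integer median of $\theta(v)$. Then $\ind_{\{\ell>\bar\theta(v)\}}\le2\Pr(\ell>\theta(v))$ for all $\ell$. Convexity of the Euclidean norm gives $\lambda^{\bar\theta}\le2\Ex\lambda^\theta$ coordinatewise, so
\begin{equation}\label{eq:median}
\langle\xi,\lambda^{\bar\theta}\rangle\le4K\qquad\text{for all }\xi\in\mathcal G.
\end{equation}
Put $\pi_v=\Pr(\theta(v)\ge\bar\theta(v))\ge1/2$. Take independent copies $\theta_1,\theta_2$ of $\theta$ and define
\[
s_i'=\frac{s_i}{2\pi_i}\ind_{\{\theta_1(i)\ge\bar\theta(i)\}},\qquad t_j'=\frac{t_j}{2\pi_j}\ind_{\{\theta_2(j)\ge\bar\theta(j)\}}.
\]
Then $|s_i'|\le|s_i|$, $|t_j'|\le|t_j|$ and $s_it_j=4\Ex s_i't_j'$.

Now colour all blocks of $\mathcal P_{\theta_1}$ and of $\mathcal P_{\theta_2}$ white or black, uniformly and independently. Let $s''$ be the restriction of $s'$ to the rows whose two blocks are both white. Let $t''$ be the restriction of $t'$ to the columns whose two blocks are both black. If $a_{ij}s_i''t_j''\ne0$, then both partitions separate $i$ from $j$. Hence
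\[
\ell_{ij}>\theta_1(i)\ge\bar\theta(i)\qquad\text{and}\qquad\ell_{ij}>\theta_2(j)\ge\bar\theta(j).
\]
It follows that $\lambda(s'',t'')\le\lambda^{\bar\theta}$, so $(s'',t'')\in W$ by \eqref{eq:median}.

For $c=1,2$ let $\chi_{ij}^c$ be the indicator that $i$ and $j$ lie in the same block of $\mathcal P_{\theta_c}$. Averaging over the colours only, we obtain
\[
s_i't_j'=16\,\Ex_{\mathrm{col}}\,s_i''t_j''+s_i't_j'\bigl(\chi_{ij}^1+\chi_{ij}^2-\chi_{ij}^1\chi_{ij}^2\bigr).
\]
Each of $\chi^1$, $\chi^2$ and $\chi^1\circ\chi^2$ restricts $A\circ\ve$ to a block diagonal matrix whose blocks have at most $r^\kappa$ vertices. Multiplying by $4a_{ij}\ve_{ij}$, summing, and averaging over $\theta_1,\theta_2$ proves \eqref{eq:det}.
\end{proof}

There are too many sets $U$ for a union bound. The next lemma replaces them by at most $N$ balls. Its proof uses the random partition of \cite{CKR}.

\begin{lem}\label{lem:balls}
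Let the nonzero entries of $Y$ be edges of a graph on $V$ with balls $B(v,h)$. If $h\ge1$ is an integer and $|U|\le e^h$, then $\|Y_U\|\le e^2\max_v\|Y_{B(v,h)}\|$.
\end{lem}

\begin{proof}
Passing to the induced graph only shrinks the balls, so we may assume that $U=V$. Choose a uniformly random order of $V$ and an independent uniform $R\in[h]$. Assign to each vertex, as its center, the first vertex within distance $R$ of it. Call a row $i$ \emph{interior} if all its neighbours have the same center as $i$. This happens whenever the first vertex of $B(i,R+1)$ lies in $B(i,R-1)$. By the AM--GM inequality, the probability $\pi_i$ that $i$ is interior satisfies
\[
\pi_i\ge\frac1h\sum_{R=1}^h\frac{|B(i,R-1)|}{|B(i,R+1)|}\ge|V|^{-2/h}\ge e^{-2}.
\]
The matrix $Y'$ consisting of the interior rows of $Y$ is block diagonal, and each block is a submatrix of some $Y_{B(v,h)}$. Since $\Ex Y'=(\pi_iY_{ij})$, we get $\|Y\|\le e^2\Ex\|Y'\|$, and the assertion follows.
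\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signs}]
The comparison of weak and strong moments of Rademacher sums \cite{DMS}, combined with \eqref{eq:Hit}, states that for every matrix $Y$,
\begin{equation}\label{eq:DMS}
(\Ex\|Y\circ\ve\|^r)^{1/r}\lesssim\Ex\|Y\circ\ve\|+\Phi_r(Y).
\end{equation}
So it is enough to show that $\Ex\|A\circ\ve\|\lesssim_\rho1+\Phi_r(A)$ when $L(A)\le1$.

Let $A'$ be as in Lemma~\ref{lem:local}. The graph of its nonzero entries has degrees at most $r^\rho$. Let $B_v$ be the ball of radius $h=\lceil\kappa\ln r\rceil$ around $v$ in this graph. Then
\[
\ln|B_v|\le r':=2\vee h\ln(1+r^\rho)\lesssim_\rho\ln^2r.
\]
Lemmas~\ref{lem:local} and \ref{lem:balls}, the bound $N^{1/r}\le e$, and \eqref{eq:DMS} give
\[
\Ex\|A\circ\ve\|\lesssim_\rho1+\Ex\max_v\|(A'\circ\ve)_{B_v}\|\lesssim1+\Phi_r(A)+\max_v\Ex\|(A'\circ\ve)_{B_v}\|.
\]
Now apply Lemma~\ref{lem:local} to $A'_{B_v}$, viewed as a matrix on the vertex set $B_v$, with $r'$ in place of $r$. The resulting submatrices have at most $(r')^{2\kappa}\lesssim_\rho r$ entries. Each of them is thus a sum of at most $C(\rho)$ matrices of the form $A\circ b$, where $b$ has at most $r$ nonzero entries, all equal to $\pm1$. Hence $\Ex\|(A'\circ\ve)_{B_v}\|\lesssim_\rho1+\Phi_r(A)$.
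\end{proof}

\section{Estimates for random moduli}\label{sect:moduli}

It remains to prove Proposition~\ref{prop:moduli}. We need a weighted form of a known bound on the number of spanning trees (cf.\ \cite{OT}).

\begin{lem}\label{lem:trees}
Let a multigraph on $h$ vertices have edge weights $y_e\ge0$, and suppose that every cut has weight at least one. Then $\sum_T\prod_{e\in T}y_e\ge2^{1-h}$, where $T$ runs over the spanning trees.
\end{lem}

\begin{proof}
We use induction on $h$; the case $h=1$ is trivial. Discard the loops. The total weight is at least $h/2$, and contracting an edge preserves the assumption. Counting pairs consisting of a tree and one of its edges, we get
\[
(h-1)\sum_T\prod_{e\in T}y_e\ge2^{2-h}\sum_ey_e\ge h2^{1-h}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moduli}]
Let $\mathcal T$ be the family of rooted trees in the complete bipartite graph on $V$ with at least two and at most $2r$ vertices. For $T\in\mathcal T$ let $c_v$ be the number of children of $v$, and put
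\[
\omega(T)=\prod_{v\in T}\Bigl(c_v!\prod_{u\text{ child of }v}|X_{uv}|^{q_v}\Bigr).
\]
Let $X^{(T)}$ be the submatrix of $X$ on the vertices of $T$, with the entries corresponding to the edges of $T$ replaced by zeros. We will prove the proposition with
\[
\Psi=e^{4\rho+6}\Bigl(\sum_{T\in\mathcal T}\omega(T)\,\Phi_r(X^{(T)})^r\Bigr)^{1/r}.
\]

\emph{Step 1. The moment of $\Psi$.} The product $\prod_vc_v!$ counts the ways to order the children in $T$, and there are at most $4^h$ ordered rooted trees with $h$ nodes. For each of them we sum over the labels of the nodes, starting from the childless ones and using $\sum_u\Ex|X_{uv}|^{q_v}\le1$. This gives
\[
\sum_{T\in\mathcal T}\Ex\,\omega(T)\le N\sum_{h\le2r}4^h\le C^r.
\]
The expression $\max_b\sum_{i,j}b_{ij}X_{ij}^{(T)}s_it_j$, with $b$ as in the definition of $\Phi_r$, is a seminorm in each of $s$ and $t$. So $\Phi_r(X^{(T)})$ is at most four times its maximum over a product of two $1/2$-nets, which has at most $5^{2r}$ elements. Applying \eqref{eq:Hit} conditionally on the moduli of the entries, we get $\Ex\Phi_r(X^{(T)})^r\le(CR_r(X))^r$. Since $\omega(T)$ and $X^{(T)}$ are independent, $\|\Psi\|_{L_r}\lesssim_\rho R_r(X)$.

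\emph{Step 2. Removing small entries.} Fix a realization of $X$ and let $Y=(|X_{ij}|)$. Then $\Phi_r(X)=\|Y\circ b\|$ for some $b\in[0,1]^{m\times n}$ with $\|b\|_2^2\le r$. Put $y_{uv}=b_{uv}^2$ and $d_v=1+\sum_uy_{uv}$.

Consider the entries with $Y_{ij}^q<y_{ij}/(d_i^\rho d_j)$ that lie in rows satisfying $2^l\le d_i<2^{l+1}$. They form a matrix whose columns have $\ell_q$-norm at most $2^{-l}$. The corresponding rows of $b$ have Euclidean length at most $2^{(l+1)/2}$. By \eqref{eq:mult}, the total contribution of such entries to $\|Y\circ b\|$, over all $l\ge0$, is at most $\sum_l2^{(1-l)/2}\le5$. The same holds with rows and columns interchanged.

We set $b$ and $y$ to zero on all these entries, keeping the numbers $d_v$ unchanged. Now $\Phi_r(X)\le10+\|Y\circ b\|$ and
\begin{equation}\label{eq:large}
Y_{uv}^{q_v}\ge\frac{y_{uv}}{d_u^\rho d_v}\qquad\text{for all }u,v.
\end{equation}

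\emph{Step 3. Passing to a well connected block.} Choose a partition of $V$ that maximizes the number of blocks minus the $y$-weight of the edges joining different blocks. Splitting a block cannot increase this quantity, so every cut inside a block has weight at least one. Merging the blocks that meet a set $U'$ cannot increase it either. Hence the edges within $U'$ that join different blocks have weight at most $|U'|$.

By the fractional version of Hall's theorem, the weight of each edge joining different blocks can be divided between its endpoints so that every vertex receives at most one. On these edges we thus have $y=y'+y''$, where $y',y''\ge0$, the row sums of $y'$ are at most one, and the column sums of $y''$ are at most one. Since $b\le\sqrt{y'}+\sqrt{y''}$ there, \eqref{eq:mult} shows that these edges contribute at most $2L(X)$. The rest is block diagonal, so for some block $U$,
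\begin{equation}\label{eq:block}
\Phi_r(X)\le10+2L(X)+\|(Y\circ b)_U\|.
\end{equation}
If $|U|=1$, we are done. Otherwise $\sum_uy_{uv}\ge1$ for every $v\in U$, so $|U|\le2r$ and $\sum_{v\in U}d_v\le4r$.

\emph{Step 4. Summing over spanning trees.} Fix a root in $U$. Every spanning tree $T$ of the complete bipartite graph on $U$ belongs to $\mathcal T$. By \eqref{eq:large} and the inequalities $c!/d^c\ge e^{-d}$ and $d\le e^d$,
\[
\omega(T)\ge\prod_{e\in T}y_e\prod_{v\in U}\frac{c_v!}{d_v^{c_v}}\,d_v^{-\rho}\ge e^{-4(\rho+1)r}\prod_{e\in T}y_e.
\]
By Lemma~\ref{lem:trees}, the sum of $\omega(T)$ over these trees is at least $e^{-(4\rho+6)r}$. Consequently, one of them satisfies $\Phi_r(X^{(T)})\le\Psi$. Each vertex has at most one parent, so the edges of this tree contribute at most $2L(X)$ to the norm of $(Y\circ b)_U$. Therefore
\[
\|(Y\circ b)_U\|\le2L(X)+\Phi_r(X^{(T)})\le2L(X)+\Psi,
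\]
and \eqref{eq:block} completes the proof.
\end{proof}

\end{document}
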